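\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{exmp}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fL}{\mathfrak L}
\newcommand{\sN}{\mathsf N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\BL}{BL}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
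\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{Brascamp--Lieb inequalities in nilpotent groups of arbitrary step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all exponents, endpoints included, for the multilinear Radon-like transforms given by homogeneous subgroups of a triangularly graded nilpotent Lie group. The step and the dimensions of the fibers are unrestricted. The exponents form a rational polytope described by filtrations of the Lie algebra. For arbitrary closed subgroups of an arbitrary Lie group, filtrations characterize the local inequality up to an $\eps$-loss.
\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}

Finner \cite{Fi} found the exponents $p_j\in[1,\infty]$ for which
\begin{equation}\label{E:main}
\int_G\prod_{j=1}^M f_j\circ\pi_j(x)\,dx\le C\prod_{j=1}^M\|f_j\|_{p_j},\qquad f_j\ge0,
\end{equation}
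when $G=\R^n$ and the $\pi_j$ are coordinate projections. General linear maps were treated in \cite{BCCT}. Huang \cite{Hu} recently did the same for the Heisenberg group and vertical projections along coordinate subspaces. In each case $G$ is a Lie group and $\pi_j:G\to G/H_j$ is the quotient map by a closed subgroup. Noncommutativity plays the role of curvature, and nilpotent groups are the model cases for multilinear Radon-like transforms \cite{TW,CDSS}. We solve the problem for a class of groups in which neither the step nor the dimensions of the fibers are restricted.

Let $\g,\h_j$ be the Lie algebras of $G,H_j$, and write $n=\dim\g$, $c_j=1/p_j$ and $\sigma=\sum_jc_j$. A \emph{filtration} of $\g$ is an increasing family of subspaces $(F_r)_{r\in\Z}$, equal to $0$ for $r\ll0$ and to $\g$ for $r\gg0$, with $[F_r,F_{r'}]\subset F_{r+r'}$. For a subspace $\h\le\g$ put
\[
Q_F(\g/\h)=\sum_{r}r\dim\big((F_r+\h)/(F_{r-1}+\h)\big),
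\]
and let $Q_F(\g)$ be the value for $\h=0$. The condition on the exponents will be
\begin{equation}\tag{$F$}\label{F}
Q_F(\g)\ge\sum_{j=1}^Mc_j\,Q_F(\g/\h_j).
\end{equation}
A \emph{Lie ellipsoid} in a Lie algebra is the unit ball $E$ of a Euclidean norm such that $[u,v]\in E$ for all $u,v\in E$. Given Lebesgue measures on $\g$ and on subspaces $\h_j$, set
\[
\Ell(\h_1,\dots,\h_M)=\sup_{E}\ |E|^{1-\sigma}\prod_{j=1}^M|E\cap\h_j|^{c_j},
\]
the supremum being over Lie ellipsoids in $\g$. If $G$ is simply connected and nilpotent and the $H_j$ are connected, these measures determine invariant measures on $G$, $H_j$ and $G/H_j$. We then write $\BL$ for the best constant in \eqref{E:main}.

\begin{definition}
A \emph{triangular grading} is a decomposition $\g=\bigoplus_{\alpha\in\Z^s\setminus\{0\}}\g_\alpha$ with $[\g_\alpha,\g_\beta]\subset\g_{\alpha+\beta}$, in which $\g_\alpha=0$ unless the last nonzero coordinate of $\alpha$ equals $1$. A subspace is \emph{homogeneous} if it is the sum of its intersections with the $\g_\alpha$.
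\end{definition}

Such an algebra is nilpotent. For a subspace $W$, let $\gr_kW$ be the span of the top-degree components of its elements, degree being measured by $\alpha_k$. It inherits a Lebesgue measure from $W$. Put $\ini W=\gr_1\cdots\gr_sW$. This subspace is homogeneous, and it equals $W$ if $W$ is homogeneous.

\begin{theorem}\label{T:main}
Let $G$ be simply connected, let $\g$ have a triangular grading, and let $H_1,\dots,H_M$ be closed connected subgroups. There is a constant $C$, depending only on $n,s,M$, such that the following hold.
\begin{enumerate}
\item[(a)] If the $\h_j$ are homogeneous, then \eqref{E:main} holds if and only if \eqref{F} holds for every filtration. The admissible $(c_1,\dots,c_M)$ form a polytope with rational vertices, and
\[
C^{-1}\Ell(\h_1,\dots,\h_M)\le\BL\le C\Ell(\h_1,\dots,\h_M).
\]
\item[(b)] For arbitrary $\h_j$, we have $\BL\le C\Ell(\ini\h_1,\dots,\ini\h_M)$.
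\end{enumerate}
\end{theorem}

In particular we obtain Finner's inequality for unitriangular matrices of any size. Let $P$ be a transitive set of pairs $(a,b)$ with $0\le a<b\le s$. The matrix units $e_{ab}$, $(a,b)\in P$, span the Lie algebra of a \emph{pattern group} $G_P$.

\begin{corollary}\label{C:pattern}
Let $G=G_P$ and $H_j=G_{P_j}$, with $P_j\subset P$ transitive. Then \eqref{E:main} holds if and only if the function
\[
\Delta(a,b)=1-\sum_{j:(a,b)\notin P_j}c_j,\qquad(a,b)\in P,
\]
is a nonnegative combination of the functions $\mathbf 1_{(a,b)}+\mathbf 1_{(b,c)}-\mathbf 1_{(a,c)}$ with $(a,b),(b,c)\in P$.
\end{corollary}

Our second theorem shows that \eqref{F} is the right condition in every Lie group. Fix Riemannian metrics on $G$ and $G/H_j$, and let $Y^\delta$ be the $\delta$-neighborhood of $Y$.

\begin{theorem}\label{T:general}
Let $H_1,\dots,H_M$ be closed subgroups of a Lie group $G$, and let $U$ be a compact neighborhood of the identity. The following are equivalent.
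\begin{enumerate}
\item[(i)] For every $\eps>0$ there is $C_\eps$ such that, for all measurable $\Omega\subset U$ and $0<\delta<1$,
\[
|\Omega|\le C_\eps\delta^{-\eps}\prod_{j=1}^M|(\pi_j\Omega)^\delta|^{c_j}.
\]
\item[(ii)] Condition \eqref{F} holds for every filtration with $F_0=0$.
\end{enumerate}
The $(c_1,\dots,c_M)$ satisfying these conditions form a polytope with rational vertices.
\end{theorem}

\begin{remark}
We expect Theorem \ref{T:main}(a) to hold for all closed connected subgroups of all simply connected nilpotent groups. We do not prove this. In that generality we prove only the necessity of \eqref{F} and the local estimate of Theorem \ref{T:general}, with its loss $\delta^{-\eps}$. The free nilpotent algebra of step three on two generators, for example, has no triangular grading.
\end{remark}

\section{Earlier results and new ingredients}

\subsection{Background}
For linear maps, Lieb \cite{Li} showed that Gaussians determine the best constant, and Bennett, Carbery, Christ and Tao \cite{BCCT} characterized its finiteness. Theorem \ref{T:main}(a) is an analogue of both results. Nonlinear perturbations of finite linear data were treated with an $\eps$-loss in \cite{BBFL} and without loss in \cite{BBBCF}; see also \cite{Du}. These theorems do not detect curvature.

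For one-dimensional fibers, the work of Christ \cite{Ch}, Tao and Wright \cite{TW} and Stovall \cite{St11} determines the exponents up to the boundary. Endpoints under a nilpotency hypothesis are in \cite{CDSS}. Loomis--Whitney inequalities in groups of step two \cite{FP,YZ,MZ} also have one-dimensional fibers.

For larger fibers, the closest work is that of Huang and Stovall \cite{HS} and Huang \cite{Hu} in the Heisenberg group, and that of Gressman \cite{Gr21,Gr22}. The paper \cite{HS} gives necessary conditions and different sufficient conditions. It also raises the question of more general nilpotent groups. Gressman uses Guth's visibility lemma \cite{Gu} to reduce boundedness on one scaling line to the uniform finiteness of certain integrals over fibers. Rose \cite{Ro} obtains multilinear estimates up to the endpoint under a rotational curvature condition. Normal subgroups are studied in \cite{CLL}.

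\subsection{What is new}
A triangular grading presents $G$ as an iterated semidirect product of vector groups. On the outermost factor we use visibility, as Gressman does. What remains is an inequality on a smaller group, weighted by an ellipsoid on which that group acts.

The main new step is to control this weight without estimating any sublevel set. The motion of the ellipsoid is recorded by finitely many bounded rational functions. We add their differentials to the visibility norm at bounded cost. After passing to leading terms, the two ellipsoids then fit together into a single Lie ellipsoid, and the induction closes. This gives the strong-type inequality directly. We use no inflation map and no analysis of quasiextremals, and we assume neither the Euclidean Brascamp--Lieb inequality nor bounds for the Radon transform.

For Theorem \ref{T:general} we reduce to subanalytic sets. We then produce a filtration from such a set by taking leading terms in the Lie algebra $t\g[t]/t^N\g[t]$.

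\subsection*{Outline}
Section \ref{S:overview} contains examples. Section \ref{S:ell} relates ellipsoids to filtrations and proves necessity. Sections \ref{S:vis} and \ref{S:lead} supply the two tools for the induction, which is carried out in Section \ref{S:strong}. Sections \ref{S:tame} and \ref{S:chain} prove Theorem \ref{T:general}.

\subsection*{Notation}
We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also $B\lesssim A$. In Sections \ref{S:vis}--\ref{S:strong}, $C$ depends only on $n,s,M$; elsewhere it may depend on the data. A point has zero-dimensional measure $1$. Indices with $c_j=0$ play no role and may be discarded.

\section{Proof overview}\label{S:overview}

\subsection{Examples}
By Lemma \ref{L:hom}, it is enough to test \eqref{F} on filtrations by homogeneous subspaces.

\begin{exmp}[Pattern groups]
Give $e_{ab}$ the degree $\epsilon_b-\epsilon_a$, where $\epsilon_1,\dots,\epsilon_s$ is the standard basis of $\Z^s$ and $\epsilon_0=0$. A homogeneous filtration is a function $w:P\to\Z$ with $w(a,c)\le w(a,b)+w(b,c)$, and \eqref{F} reads $\sum_P\Delta w\ge0$. Corollary \ref{C:pattern} now follows from Theorem \ref{T:main} and Farkas' lemma.

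If no two pairs of $P$ can be composed, the condition is Finner's, namely $\Delta=0$. If $P$ consists of the pairs $(0,i)$, $(i,s)$ for $0<i<s$, together with $(0,s)$, then $G_P$ is a Heisenberg group. In this case the corollary contains the main theorem of \cite{Hu}.
\end{exmp}

\begin{exmp}[Rows and columns]
Let $G$ be the full unitriangular group, which has step $s\ge2$, and let $\kappa=2/((s-1)(2s-1))$. Give the subgroup supported in row $a$ the exponent $c=\kappa a$, and the subgroup supported in column $b$ the exponent $c=\kappa(s-b)$. Then $\Delta(a,b)=\frac\kappa2(s+1-2(b-a))$. This is $\kappa/2$ times the sum of all the functions in Corollary \ref{C:pattern}, so \eqref{E:main} holds. For $s=2$ it is the $L^{3/2}\to L^3$ bound for the planar Radon transform.
\end{exmp}

\begin{exmp}[Heisenberg groups with arbitrary subspaces]
Give $x,y\in\R^d$ and the center the degrees $(1,0),(0,1),(1,1)$. Let $\h_j$ be any subspace of the $x$-space for $j\le m$, and of the $y$-space for $j>m$. Put
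\[
\alpha(V)=\sum_{j\le m}c_j\dim(V\cap\h_j)-(\sigma-1)\dim V,
\]
and define $\beta$ in the same way using $j>m$. The dilations force $\alpha(\R^d)=\beta(\R^d)=\sigma-1$.

A homogeneous filtration consists of increasing families $A_r,B_r\le\R^d$ and a weight $\tau$ for the center, with $A_r\perp B_{\tau-1-r}$. Summation by parts turns \eqref{F} into
\[
\sum_r\big(\sigma-1-\alpha(A_r)-\beta(B_{\tau-1-r})\big)\ge0.
\]
This follows if $\alpha(V)+\beta(W)\le\sigma-1$ whenever $V\perp W$, which is condition (C1) of \cite{HS}. Hence the necessary conditions of \cite{HS} are sufficient.
\end{exmp}

\begin{exmp}[Further gradings]
Abelian groups are the case $s=1$, where every subgroup is homogeneous. Block unitriangular groups are graded like pattern groups. So is the nilradical of a Borel subalgebra of a split simple algebra of type $A$--$D$, $E_6$ or $E_7$: order the simple roots so that each has coefficient $1$ in the highest root of its component of the subsystem spanned by it and its predecessors. A space of polynomials on $\R^d$ that is invariant under translations and dilations gives a further example. Extend it by the translations, which get degree $(1,0)$, and give forms of degree $r$ the degree $(-r,1)$.

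To illustrate part (b), let $\g$ have basis $X,Y_1,\dots,Y_d$ with $[X,Y_r]=Y_{r+1}$ for $r<d$. Take $\h_1=\R X$ and $\h_2=\R(X+Y_1)$, so that $\ini\h_2=\R Y_1$. Condition \eqref{F} holds for the initial subspaces with $c_1=\frac{d^2-d+2}{d(d+1)}$ and $c_2=\frac2{d+1}$. This is the strong-type endpoint bound for the moment curve \cite{Ch,St09}.
\end{exmp}

\subsection{Proof sketch in the first Heisenberg group}
Let $[X,Y]=T$, $\h_1=\R X$, $\h_2=\R Y$ and $c_1=c_2=2/3$. Visibility attaches an ellipse $D$ to each point of the $(Y,T)$-plane, and the problem reduces to showing that $\int\|Y+xT\|_D^{-2}dx\lesssim|D|$. The integrand, divided by $|D|$, is a constant multiple of the angular speed of the line through $Y+xT$ in the metric $D$. So the integral is bounded for an algebraic reason. Moreover, a multiple of $X$ with unit angular speed is exactly what is needed to complete the leading part of $D$ to a Lie ellipsoid. Lemma \ref{L:glue} is the general form of this observation.

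\section{Ellipsoids and filtrations}\label{S:ell}

In this section $\g$ is any real Lie algebra, and $\pi_j$ also denotes the map $\g\to\g/\h_j$. For an ellipsoid $E$ we have $|E|\sim|\pi_jE|\,|E\cap\h_j|$. Therefore
\begin{equation}\label{E:ratio}
\Ell\sim\sup_E|E|\prod_j|\pi_jE|^{-c_j}.
\end{equation}

\begin{lemma}\label{L:poly}
The set of $c\in[0,1]^M$ satisfying \eqref{F} for all filtrations is a polytope with rational vertices, possibly empty. The same is true for the filtrations with $F_0=0$.
\end{lemma}

\begin{proof}
Every filtration arises from a complete flag $V_1<\dots<V_n$ and integers $w_1\le\dots\le w_n$, with $F_r$ the largest $V_a$ such that $w_a\le r$. When $[V_a,V_b]\ne0$, let $\ell(a,b)$ be the least $\ell$ with $[V_a,V_b]\subset V_\ell$. The bracket condition says that $w_{\ell(a,b)}\le w_a+w_b$. Also $Q_F(\g/\h_j)=\sum_{a\in I_j}w_a$, where $I_j=\{a:V_a+\h_j\ne V_{a-1}+\h_j\}$.

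There are finitely many possibilities for $(\ell,I_1,\dots,I_M)$. For each one that occurs, $w$ ranges over the integer points of a rational polyhedral cone, and it suffices to test \eqref{F} on its generators. If $F_0=0$, add the constraint $w_1\ge0$. This is equivalent to imposing $w_1>0$, because we may add a small multiple of $(1,\dots,1)$ to $w$.
\end{proof}

Given a filtration, choose a basis $e_a$ adapted to the flag above. For $0<t\le1$, let $E_t$ be the ellipsoid with orthonormal basis $\eps_0t^{w_a}e_a$. If $\eps_0$ is small, every $E_t$ is a Lie ellipsoid, and
\begin{equation}\label{E:Et}
|E_t|\sim t^{Q_F(\g)},\qquad|\pi_jE_t|\sim t^{Q_F(\g/\h_j)}.
\end{equation}

The next proposition is a Hilbert--Mumford criterion, and the proof is of the usual kind; compare \cite{Ke}. For an $\R[[t]]$-lattice $\Lambda$ in $V\otimes\R((t))$, let $\ord\Lambda$ be the order in $t$ of the determinant of a basis.

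\begin{proposition}\label{P:HM}
$\Ell<\infty$ if and only if \eqref{F} holds for all filtrations.
\end{proposition}

\begin{proof}
Necessity follows from \eqref{E:ratio} and \eqref{E:Et}. Since $\log\Ell$ is convex in $c$, Lemma \ref{L:poly} lets us assume that $c$ is rational in proving sufficiency.

Suppose $\Ell=\infty$. Lie ellipsoids form a semialgebraic family, and the ratio in \eqref{E:ratio} is a semialgebraic function. By curve selection, the ratio tends to $\infty$ as $t\to0^+$ along a curve of Lie ellipsoids with orthonormal bases given by convergent Laurent series in $t$. Let $\Lambda$ be the lattice spanned by such a basis. Its structure constants are bounded, so $[\Lambda,\Lambda]\subset\Lambda$. The divergence says that $\ord\Lambda<\sum c_j\ord\pi_j\Lambda$.

Put $F_r=\{v(0):v\in\g[[t]],\ t^rv\in\Lambda\}$. This is a filtration, and the Smith normal form gives $\ord\Lambda=Q_F(\g)$. The subspaces defined in the same way from $\pi_j\Lambda$ contain $\pi_jF_r$. Hence $\ord\pi_j\Lambda\le Q_F(\g/\h_j)$, and \eqref{F} fails.
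\end{proof}

\begin{lemma}\label{L:nec}
If $G$ is simply connected and nilpotent and the $H_j$ are connected, then $\Ell\le C\BL$ with $C=C(n,M)$. In any Lie group, \textup{(i)} implies \textup{(ii)} in Theorem \ref{T:general}.
\end{lemma}

\begin{proof}
Let $E$ be a Lie ellipsoid and $\Omega=\exp E$. By the Baker--Campbell--Hausdorff formula, $\Omega\exp(E\cap\h_j)\subset\exp(CE)$. Every coset of $H_j$ that meets $\Omega$ meets this product in a set of measure at least $|E\cap\h_j|$. So $|\pi_j\Omega|\lesssim|E|/|E\cap\h_j|$, and we take $f_j=\mathbf 1_{\pi_j\Omega}$.

In a general group, let $F_0=0$ and $\Omega=\exp(\eps_1E_t)$, with $\eps_1$ small enough for the series to converge. If $\delta=t^N$ with $N>w_n$ and $t$ is small, then $(\pi_j\Omega)^\delta\subset\pi_j\exp(2\eps_1E_t)$. The same argument and \eqref{E:Et} bound its measure by $Ct^{Q_F(\g/\h_j)}$. Letting $t\to0$ and then $\eps\to0$ in (i) gives \eqref{F}.
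\end{proof}

\section{Visibility}\label{S:vis}

This section contains a version of Guth's visibility lemma \cite{Gu} and of Zhang's wedge product estimate \cite{RZ}; see also \cite{CV,ZK,Gr22}. We need to allow rational functions, so we include a short proof based on a greedy iteration.

A \emph{web} on $\R^d$ is a finite sum
\[
\omega(z,v)=\sum_it_i\,|d\phi_i(z)v|,\qquad t_i>0,\quad\phi_i=\arctan(p_i/q_i),
\]
where $p_i,q_i$ are polynomials of degree at most $N_i$ and $q_i$ has no real zero. Its \emph{degree} is $\deg\omega=\sum t_iN_i$. It is \emph{definite} if each $\omega(z,\cdot)$ is a norm, and we then write $E^\omega_z$ for the unit ball.

\begin{lemma}\label{L:bezout}
Let $\omega$ be definite, and let $\Gamma:\R^r\to\R^d$ be a polynomial immersion of degree at most $N$. Then
\[
\int_{\R^r}\big|\{v\in\R^r:d\Gamma(\tau)v\in E^\omega_{\Gamma(\tau)}\}\big|^{-1}d\tau\le C_r(N\deg\omega)^r.
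\]
\end{lemma}

\begin{proof}
Put $\xi_i=d(\phi_i\circ\Gamma)$. The polar of the body in the integrand is the zonotope $\sum t_i[-\xi_i,\xi_i]$. By John's theorem, the integrand is comparable to the volume of this zonotope, which is
\[
2^r\sum_{i_1<\dots<i_r}t_{i_1}\cdots t_{i_r}|\xi_{i_1}\wedge\dots\wedge\xi_{i_r}|.
\]
The map $(\phi_{i_1},\dots,\phi_{i_r})\circ\Gamma$ takes values in $(-\frac\pi2,\frac\pi2)^r$. By B\'ezout's theorem, each value has at most $\prod_lNN_{i_l}$ nondegenerate preimages. The area formula completes the proof.
\end{proof}

\begin{lemma}\label{L:double}
Let $\omega$ be definite, let $S\subset\R^d$ be compact, and suppose that $\int_S|E^\omega_z|^{-1}dz\le\kappa$, where $\kappa>0$. There is a web $\omega'$ of degree $\lesssim\kappa^{1/d}$ such that $|E_z^{\omega+\omega'}|\le\frac12|E^\omega_z|$ on $S$.
\end{lemma}

\begin{proof}
Write $E_z=E_z^\omega$. Consider the cubes $I$ of a grid of side $\rho$ that meet $S$. For small $\rho$, the integral of $|E_z|^{-1}$ over their union is at most $2\kappa$, and $E_z\subset2E_{z'}$ for $z,z'\in I$. For each $I$, John's theorem gives vectors $v_1,\dots,v_d$ that lie in every $E_z$, $z\in I$, and span a parallelepiped $R_I$ with $|R_I|\sim|E_z|$.

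For small $\eta$, pack at least half of each $I$ with disjoint translates of $\eta R_I$. There are $\lesssim\kappa\eta^{-d}$ translates in all. By the polynomial ham sandwich theorem \cite{ST}, a nonzero polynomial $p$ of degree $N\lesssim\kappa^{1/d}/\eta$ bisects each of them. For large $A$, the function $\phi=\arctan(Ap)$ is at least $1$ on a third of each translate and at most $-1$ on another third. The $L^1$ Poincar\'e inequality on each translate yields
\[
\sum_{l=1}^d\int_I\eta\,|d\phi(z)v_l|\,dz\gtrsim\rho^d.
\]

Let $\omega'(z,v)$ be $C'\eta$ times the average of $|d\phi(z+w)v|$ over the points $w$ of a fine finite grid in $[-\rho,\rho]^d$. This is a web of degree $C'\eta N$. For $z\in I$ we have $I\subset z+[-\rho,\rho]^d$. So if $C'=C'(d)$ is large and the grid is fine enough, then for every $z\in I$ some $v_l\in E_z$ satisfies $\omega'(z,v_l)\ge2d$.

It follows that $E_z^{\omega+\omega'}\subset E_z\cap\{|\xi|\le1\}$ for a linear form $\xi$ with $\xi(v_l)\ge2d$. Among the sections of $E_z$ parallel to $\ker\xi$, the central one is largest. Also $E_z$ contains the double cone over this section with vertices $\pm v_l$. Hence the slab contains at most half of the volume of $E_z$.
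\end{proof}

\begin{proposition}\label{P:vis}
Let $\mu$ be a continuous, compactly supported probability density on $\R^d$. There is a definite web $\omega$ with $\deg\omega\lesssim1$ and $\mu(z)|E_z^\omega|\le1$ for all $z$.
\end{proposition}

\begin{proof}
Begin with $\omega=\sum_l|d\arctan z_l|$. Then $\mu|E^\omega|\le2^k$ for some $k\ge0$. If $k\ge1$, the set $S=\{\mu|E^\omega|\ge2^{k-1}\}$ is compact and $\int_S|E^\omega|^{-1}\le2^{1-k}$. By Lemma \ref{L:double}, adding a web of degree $\lesssim2^{-k/d}$ achieves $\mu|E^\omega|\le2^{k-1}$ everywhere. Repeat until $k=0$. The degrees that were added form a convergent geometric series.
\end{proof}

\section{Leading terms}\label{S:lead}

Let $V=\bigoplus_{r\in\Z}V^r$ be a graded space, and let $\gr W$ be the span of the top-degree components of a subspace $W$. It is the limit of the dilates of $W$ in the Grassmannian. Hence
\begin{equation}\label{E:semi}
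\dim\gr W=\dim W,\qquad\dim(\gr W+W')\le\dim(W+W')\quad\text{for graded }W'.
\end{equation}
In a graded Lie algebra we also have $[\gr W,\gr W']\subset\gr[W,W']$. Applying these facts to each $F_r$, for each of the $s$ coordinates, gives the following.

\begin{lemma}\label{L:hom}
Suppose the $\h_j$ are homogeneous and $F$ violates \eqref{F}. Then $(\ini F_r)_r$ is a filtration that violates \eqref{F}. \qed
\end{lemma}

Let $D\subset V$ be an ellipsoid with norm $\|\cdot\|$. Define the ellipsoid $\gr D$ by declaring the $V^r$ orthogonal and setting
\[
\|v\|_{\gr}=\min\{\|v+w\|:w\in V^{<r}\},\qquad v\in V^r.
\]
This operation commutes with linear isomorphisms that preserve degree. By Gram--Schmidt, $|\gr D|=|D|$. Applying the same construction inside $W$ gives an ellipsoid in $\gr W$ of measure $|D\cap W|$. It is contained in $\gr D$, because the minimum is taken over fewer $w$. Thus
\begin{equation}\label{E:grvol}
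|D\cap W|\le|\gr D\cap\gr W|.
\end{equation}

Now let $\g$ have a triangular grading. Let $\fa_k$ be the sum of the $\g_\alpha$ whose last nonzero coordinate is the $k$-th, and put
\[
\fk_k=\fa_1\oplus\dots\oplus\fa_k,\qquad\n_k=\fa_{k+1}\oplus\dots\oplus\fa_s,\qquad K_k=\exp\fk_k.
\]
Each $\fa_k$ is abelian, $\n_k$ is an ideal, and $K_k=\exp(\fa_k)\rtimes K_{k-1}$. Fix $k\ge1$ and grade by $\alpha_k$. Then $\fk_{k-1}$ has degree $0$ and $\fa_k$ has degree $1$.

\begin{lemma}\label{L:glue}
Let $D$ be a Lie ellipsoid in $\n_k$, and put $D_z=\Ad_{\exp z}^{-1}D$ for $z\in\fa_k$. There is a web $\omega_D$ on $\fa_k$ of degree $\lesssim1$ with the following property. If $\omega\ge\omega_D$ is definite and $z\in\fa_k$, there is a Lie ellipsoid $D'_z$ in $\n_{k-1}=\fa_k\oplus\n_k$ such that
\[
C^{-1}D'_z\subset E^\omega_z\times\gr D_z\subset CD'_z.
\]
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the norm of $D$. The norm of $D_z$ is $\|v\|_z=\|\Ad_{\exp z}v\|$. For each degree $r$ occurring in $\n_k$, let $P_r(z)$ be the orthogonal projection, for $\|\cdot\|$, onto $\Ad_{\exp z}\n_k^{\le r}$.

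In an orthonormal basis, $P_r=A(A^TA)^{-1}A^T$, where $A(z)$ is a polynomial matrix of full rank and degree at most $n$. So the entries $P_r^{ab}$ are rational functions of degree $\lesssim1$, without real poles, and with values in $[-1,1]$. Put
\[
\omega_D=2\sum_{r,a,b}|d\arctan P_r^{ab}|.
\]
Then $\deg\omega_D\lesssim1$, and $\|\partial_uP_r(z)\|\le\omega_D(z,u)$ for $u\in\fa_k$.

Fix $z$, and let $\|\cdot\|_{\gr}$ be the norm of $\gr D_z$. For $v\in\n_k^r$, choose $\tilde v\in v+\n_k^{<r}$ with $\|\tilde v\|_z=\|v\|_{\gr}$. Differentiate the identity $P_r(z')\Ad_{\exp z'}\tilde v=\Ad_{\exp z'}\tilde v$ at $z'=z$ in the direction $u$. Since $\fa_k$ is abelian, we get
\[
(1-P_r(z))\Ad_{\exp z}[u,\tilde v]=(\partial_uP_r(z))\Ad_{\exp z}\tilde v.
\]
The norm of the left side is the $\|\cdot\|_z$-distance from $[u,\tilde v]$ to $\n_k^{\le r}$. Now $[u,\tilde v]\in[u,v]+\n_k^{\le r}$, and $[u,v]$ has degree $r+1$. So this distance is $\|[u,v]\|_{\gr}$, and
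\[
\|[u,v]\|_{\gr}\le\omega(z,u)\|v\|_{\gr}.
\]

If $v'\in\n_k^{r'}$, then $[v,v']$ is the component of degree $r+r'$ of $[\tilde v,\tilde v']$, which has no higher components. Since $D_z$ is a Lie ellipsoid, $\|[v,v']\|_{\gr}\le\|v\|_{\gr}\|v'\|_{\gr}$. Finally $[\fa_k,\fa_k]=0$.

Decomposing into homogeneous components, we find that the body $B=E_z^\omega\times\gr D_z$ satisfies $[B,B]\subset CB$. A suitable constant multiple of its John ellipsoid serves as $D'_z$.
\end{proof}

\section{The strong-type inequality}\label{S:strong}

Fix Lebesgue measures on the $\fa_k$ whose product is the given measure on $\g$. Write $\ini_k=\gr_1\cdots\gr_k$, and let $\ini_0$ be the identity. All subspaces below carry Lebesgue measures, and direct sums carry product measures.

\begin{proposition}\label{P:weighted}
Suppose $\sigma\ge1$ and $0\le k\le s$. Let $H_j\le K_k$ be closed connected subgroups, let $W_j\le\n_k$ be subspaces, and let $D$ be a Lie ellipsoid in $\n_k$. Put
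\[
\mathcal E=\Ell\big(\ini_k(\h_1\oplus W_1),\dots,\ini_k(\h_M\oplus W_M)\big).
\]
For all continuous $f_j\ge0$ on $K_k/H_j$,
\begin{equation}\label{E:weighted}
\int_{K_k}\prod_j\Big(f_j(xH_j)\,|\Ad_x^{-1}D\cap W_j|\Big)^{c_j}dx\lesssim\mathcal E\,|D|^{\sigma-1}\prod_j\Big(\int f_j\Big)^{c_j}.
\end{equation}
\end{proposition}

\begin{proof}
For $k=0$ this is the definition of $\Ell$. Let $k\ge1$, and assume the result for $k-1$. Write $\gr=\gr_k$ and $x=\exp(z)y$, with $z\in\fa_k$ and $y\in K_{k-1}$. Then $dx=dz\,dy$.

Insert a continuous, compactly supported cutoff $0\le\chi\le1$ on the left of \eqref{E:weighted}. It suffices to bound the resulting integral $J$, which we may assume is positive. Let $J(z)$ be the inner integral in $y$, and let $\mu(z)=J(z)/J$. Add $\omega_D$ to the web that Proposition \ref{P:vis} gives for $\mu$. We obtain a definite web $\omega\ge\omega_D$, with unit balls $E_z$, such that
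\begin{equation}\label{E:mu}
\deg\omega\lesssim1,\qquad\mu(z)|E_z|\le1.
\end{equation}

\textbf{Step 1.} Let $H'_j=H_j\cap K_{k-1}$, and let $\bar\h_j$ be the projection of $\h_j$ to $\fa_k$ along $\fk_{k-1}$. Then $\gr\h_j=\h'_j\oplus\bar\h_j$, and we normalize the measures on the summands accordingly. Put $W'_j=\bar\h_j\oplus\gr W_j\le\n_{k-1}$. Thus
\[
\ini_{k-1}(\h'_j\oplus W'_j)=\ini_k(\h_j\oplus W_j).
\]
Define
\[
u_j(x)=|\Ad_y^{-1}E_z\cap\bar\h_j|^{-1}.
\]
This function is continuous. It is right $H'_j$-invariant, because $H'_j$ acts unipotently on $\bar\h_j\cong\h_j/\h'_j$.

The map $\Ad_y$ preserves degrees and both summands of $\n_{k-1}$. By \eqref{E:grvol} and Lemma \ref{L:glue},
\[
|\Ad_x^{-1}D\cap W_j|\le|\Ad_y^{-1}(\gr D_z)\cap\gr W_j|\sim u_j(x)\,|\Ad_y^{-1}D'_z\cap W'_j|.
\]
Also $|D'_z|\sim|E_z||D|$. For fixed $z$, apply the inductive hypothesis to $H'_j,W'_j,D'_z$ and the functions $y\mapsto f_j(xH_j)u_j(x)$. This gives
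\[
J(z)\lesssim\mathcal E\,(|E_z||D|)^{\sigma-1}\prod_jg_j(z)^{c_j},\qquad g_j(z)=\int_{K_{k-1}/H'_j}f_j(xH_j)u_j(x)\,dy.
\]
Multiply by $\mu(z)^{\sigma-1}$ and use \eqref{E:mu}. We obtain
\[
J\mu(z)^\sigma\lesssim\mathcal E|D|^{\sigma-1}\prod_jg_j(z)^{c_j}.
\]
Take the power $1/\sigma$, integrate in $z$, and apply H\"older's inequality:
\begin{equation}\label{E:holder}
J\lesssim\mathcal E|D|^{\sigma-1}\prod_j\Big(\int_{\fa_k}g_j\Big)^{c_j}.
\end{equation}

\textbf{Step 2.} It remains to show that $\int g_j\lesssim\int f_j$. Drop the index $j$. Integration in stages gives
\[
\int_{\fa_k}g=\int_{K_k/H'}f(xH)u(x)\,dx=\int_{K_k/H}f(xH)\int_{H/H'}u(xh)\,dh\,dx.
\]
By \cite[Theorem 1.2.12]{CG}, there is a map $\gamma(\tau)=\exp(\tau_1U_1)\cdots\exp(\tau_rU_r)$, with $U_l\in\h$, such that $\tau\mapsto\gamma(\tau)H'$ is a measure-preserving diffeomorphism of $\R^r$ onto $H/H'$. Fix $x$ and write $x\gamma(\tau)=\exp(\Gamma(\tau))y(\tau)$. Then $\Gamma:\R^r\to\fa_k$ is a polynomial of degree $\lesssim1$.

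Right multiplication by $\exp(tU)$, $U\in\h$, moves the coordinate $z$ with velocity $\Ad_y\bar U$, where $\bar U\in\bar\h$ is the projection of $U$. Hence $d\Gamma(\tau)$ is a measure-preserving isomorphism $\R^r\to\bar\h$ followed by $\Ad_{y(\tau)}$. Therefore
\[
u(x\gamma(\tau))=|\{v:d\Gamma(\tau)v\in E_{\Gamma(\tau)}\}|^{-1}.
\]
By Lemma \ref{L:bezout}, the integral over $H/H'$ is $\lesssim1$. Together with \eqref{E:holder}, this closes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We may assume $\g\ne0$. For a large integer $L$, the weights $-\sum_kL^k\alpha_k$ define a filtration with $Q_F(\g)<0$ and $Q_F(\g/\h)\ge Q_F(\g)$ for every $\h$. It violates \eqref{F} if $\sigma<1$. In that case $\Ell=\infty$, and (b) is trivial.

If $\sigma\ge1$, take $k=s$ in Proposition \ref{P:weighted} and replace $f_j$ by $f_j^{p_j}$. This gives (b) for continuous functions. Monotone convergence extends it to lower semicontinuous functions, and outer regularity extends it to all measurable functions. Part (a) follows from (b), Lemma \ref{L:nec}, Proposition \ref{P:HM} and Lemma \ref{L:poly}.
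\end{proof}

\section{Subanalytic sets}\label{S:tame}

For the rest of the paper we assume (ii) of Theorem \ref{T:general} and prove (i). The other assertions of that theorem are contained in Lemmas \ref{L:poly} and \ref{L:nec}. By translation and compactness, we may take $U$ to be a small closed cube in an analytic chart. We regard each $\pi_j$ as an analytic submersion into $\R^{n_j}$ defined near $U$.

\emph{Definable} will mean globally subanalytic. We use the following standard facts \cite{DM}. Definable families admit definable choice. Their members have boundedly many components. Definable maps are piecewise analytic. We also use Paw\l ucki's Puiseux theorem with parameters \cite{Pa}: if $\phi$ is bounded and definable on $(0,1)^n\times(0,\delta_0)$, then for some $u_0$ and some integer $q\ge1$, the map $\phi(u,t^q)$, $t>0$, agrees near $(u_0,0)$ with an analytic map.

Volume is not a definable function, but it has a definable substitute.

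\begin{lemma}\label{L:box}
Let $\{A_p\}$ be a definable family of subsets of a bounded set in $\R^k$. There is a function $\nu(A_p)\ge0$, definable in $p$, such that
\[
\nu(A_p)\le|A_p|\le C_\eps\nu(A_p)^{1-\eps}\qquad(0<\eps<1).
\]
When $\nu(A_p)>0$, there is an injection $\phi_p:(0,1)^k\to A_p$, definable jointly with $p$, whose Jacobian determinant equals $\nu(A_p)$ almost everywhere.
\end{lemma}

\begin{proof}
For $k=0$, let $\nu$ be the cardinality. For $k>0$, let $(a(x'),a(x')+\ell(x'))$ be the leftmost longest open interval in the slice of $A_p$ over $x'\in\R^{k-1}$. Put $\ell=0$ if there is no such interval. Say $\ell\le L$.

Apply the inductive hypothesis to the sets $A_{p,\rho}=\{\ell\ge\rho\}$, $0<\rho\le L$. Choose $\rho=\rho(p)$ definably so that $\rho\,\nu(A_{p,\rho})$ is at least half of its supremum, and call this value $\nu(A_p)$. Put $\phi_p(u',u_k)=(x',a(x')+\rho u_k)$, where $x'=\phi_{p,\rho}(u')$. This map has the stated Jacobian, which gives the lower bound for $|A_p|$. Slices have boundedly many components, so
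\[
|A_p|\lesssim\int_0^L|A_{p,\rho}|\,d\rho\le C_\eps\int_0^L\big(2\nu(A_p)/\rho\big)^{1-\eps}d\rho.\qedhere
\]
\end{proof}

\begin{lemma}\label{L:MC}
Let $\fL$ be a finite-dimensional Lie algebra graded in positive degrees. Let $\Theta$ be a smooth $\fL$-valued $1$-form on a manifold, with $d\Theta(Z,Z')=-[\Theta Z,\Theta Z']$. At some point, the image $T$ of $\Theta$ is such that $\gr T$ is a subalgebra.
\end{lemma}

\begin{proof}
Choose a point near which $\Theta\bmod\fL^{\le i}$ has constant rank for every $i$. Any $v\in T\cap\fL^{\le i}$ is then the value of $\Theta Z$ for a local vector field $Z$ with $\Theta Z\in\fL^{\le i}$ throughout. Choose $Z'$ in the same way for $v'\in T\cap\fL^{\le i'}$. Then
\[
\Theta[Z,Z']=[\Theta Z,\Theta Z']+Z(\Theta Z')-Z'(\Theta Z).
\]
The last two terms have degree at most $\max(i,i')<i+i'$. So the left side lies in $T\cap\fL^{\le i+i'}$, and its component of degree $i+i'$ is the bracket of the components $v^{i}$ and $v'^{\,i'}$.
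\end{proof}

\begin{proposition}\label{P:tame}
Let $\mathcal B$ be a definable family of subsets of $U$, and let $b<\sum c_jb_j$. If $\delta$ is small, no $B\in\mathcal B$ satisfies $|B|\ge\delta^b$ and $|\pi_jB|\le\delta^{b_j}$ for all $j$.
\end{proposition}

\begin{proof}
Suppose that such sets exist for arbitrarily small $\delta$. Choose rationals $r>b$ and $r_j<r'_j<b_j$ with $r<\sum c_jr_j$.

\textbf{Step 1.} Consider the set of $\delta$ for which some $B\in\mathcal B$ has $\nu(B)\ge\delta^r$ and $\nu(\pi_jB)\le\delta^{r'_j}$ for all $j$. It is definable, and by Lemma \ref{L:box} it accumulates at $0$. So it contains an interval $(0,\delta_0)$. Choose such a $B(\delta)$ definably, with injection $\phi(\cdot,\delta)$. Then $|\pi_jB(\delta)|\lesssim\delta^{r_j}$. Choose $u_0$ and $q$ so that $\phi(u,t^q)$ is analytic near $(u_0,0)$. Replacing $q$ by a multiple, we may assume
\begin{equation}\label{E:q}
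n+qr<q\sum c_jr_j.
\end{equation}

Let $\theta(u,t):\R^n\to\g$ be the pullback of the left Maurer--Cartan form under $u\mapsto\phi(u,t^q)$. Then $\det\theta$ is a nonvanishing analytic function times $t^e$, where $e\le qr$.

Up to nonvanishing analytic factors, the $n_j\times n_j$ minors of $\theta\bmod\h_j$ are those of $d_u(\pi_j\phi)$. Apply the area formula on coordinate $n_j$-planes, where the number of nondegenerate preimages is uniformly bounded. It shows that the absolute value of each minor has integral $O(t^{qr_j})$ over a neighborhood of $u_0$. By analyticity, each minor is divisible by a power of $t$ with exponent at least $qr_j$.

\textbf{Step 2.} Fix an integer $N>qr+1$. Let $\fL=t\g[t]/t^N\g[t]$, graded by powers of $t$, and let $\fL_j=t\h_j[t]/t^N\h_j[t]$. Substitute $u=u_0+\sum_{i=1}^{N-1}t^iu_i$ in $\theta(u,t)\,du$, and reduce modulo $t^N$. The result is an $\fL$-valued form $\Theta$ in the variables $u_1,\dots,u_{N-1}\in\R^n$. It satisfies the Maurer--Cartan equation, because $\theta$ does so for each $t$.

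At any point, the image of $\Theta$ is $T=t\Lambda/t^N\g[[t]]$, where $\Lambda=\theta(u(t),t)\R[[t]]^n$. Step 1 gives $\ord\Lambda=e$ and $\ord\pi_j\Lambda\ge qr_j$. Hence
\begin{equation}\label{E:codim}
\codim T\le qr,\qquad\codim(T+\fL_j)\ge qr_j.
\end{equation}
By Lemma \ref{L:MC}, we may choose the point so that $\gr T$ is a subalgebra. By \eqref{E:semi}, it also satisfies \eqref{E:codim}.

\textbf{Step 3.} We finish with a Borel fixed point argument. The operator $\partial=t^2\,d/dt$ is a nilpotent derivation of $\fL$ that preserves each $\fL_j$. Let $T'=\lim_{\lambda\to\infty}e^{\lambda\partial}\gr T$, the limit being taken in the Grassmannian. It is a $\partial$-invariant subalgebra satisfying \eqref{E:codim}. It is graded, because dilations fix $\gr T$ and conjugate $\partial$ to its multiples.

Write $T'=\bigoplus_{i=1}^{N-1}t^iF_i$. Invariance under $\partial$ says that the $F_i$ increase. Put $F_i=0$ for $i\le0$ and $F_i=\g$ for $i\ge N$. This is a filtration, and
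\[
Q_F(\g)=\sum_{i\ge0}\codim F_i\le n+qr,\qquad Q_F(\g/\h_j)=\sum_{i\ge0}\codim(F_i+\h_j)\ge qr_j.
\]
By \eqref{E:q}, it violates (ii).
\end{proof}

\section{From subanalytic sets to arbitrary sets}\label{S:chain}

We select sets that maximize $|A\cap B|/|B|^\lambda$, as with the central sets of \cite{TW}, but we let $\lambda$ increase through $[0,1]$. The resulting chain is analogous to a Harder--Narasimhan filtration. The bookkeeping uses coarse dimensions, as in \cite{HW}.

Fix a sequence $\delta=\delta_i\to0$ and a nonprincipal ultrafilter. From now on, a \emph{set} means a sequence of sets, and operations are performed termwise. Let $\sN(S)$ be the number of cubes of the $\delta$-grid that meet $S$. Define
\[
d(S)=\lim\frac{\log\sN(S)}{\log(1/\delta)},
\]
the limit being taken along the ultrafilter, with $d(\emptyset)=-\infty$. Note that $d(S\cup S')=\max(d(S),d(S'))$. For nonempty $S\subset U$, put
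\[
e_j(S)=d(S)-d(\pi_jS),\qquad\Phi(S)=d(S)-\sum_jc_jd(\pi_jS)=(1-\sigma)d(S)+\sum_jc_je_j(S).
\]
Call $B\subset U$ \emph{tame} if its terms belong to a single definable family. Proposition \ref{P:tame}, applied to $B^\delta\cap U$, gives
\begin{equation}\label{E:tamePhi}
\Phi(B)\le\Phi_*:=n-\sum_jc_jn_j\qquad\text{for nonempty tame }B.
\end{equation}
If (i) fails, maximal $\delta$-separated subsets of a sequence of counterexamples form a set $A$ with $\Phi(A)>\Phi_*$. It therefore suffices to prove that $\Phi(A)\le\Phi_*$ for every nonempty $\delta$-separated $A\subset U$.

Call a tame set $B$ \emph{$\eta$-regular} if, for all $j$ and all $Y$,
\[
d(B\cap\pi_j^{-1}Y)\le d(Y)+e_j(B)+\eta.
\]
The cube $U$ is $0$-regular.

\begin{lemma}\label{L:select}
Let $A\subset U$ be nonempty, and let $\lambda,\eta>0$. There is an $\eta$-regular tame set $B$ such that, for all nonempty tame $B'$,
\begin{equation}\label{E:max}
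d(A\cap B')-\lambda d(B')\le d(A\cap B)-\lambda d(B)+\eta.
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa=\eta/(2Mn)$ and $0<\gamma<\min(\kappa\eta/2,\lambda\eta/2,\eta/2)$. Choose a tame set $B_0$ at which
\[
\Psi(B)=d(A\cap B)-\lambda d(B)-\kappa\sum_jd(\pi_jB)
\]
is within $\gamma$ of its supremum over tame sets. Put $a_j=e_j(B_0)+\eta/2$. Let $Y_j$ be the tame set of points $y$ with
\[
\nu\Big(\big(B_0\cap\pi_j^{-1}(\{y\}^\delta)\big)^\delta\Big)\ge\delta^{n-a_j}.
\]
By Lemma \ref{L:box}, the part of $B_0$ over $\{y\}^\delta$ meets $\gtrsim\delta^{-a_j}$ grid cubes if $y\in Y_j$, and at most $\delta^{-a_j-o(1)}$ cubes otherwise. The first bound gives
\[
d(Y_j)\le d(B_0)-a_j=d(\pi_jB_0)-\eta/2.
\]
If $B_0\cap\pi_j^{-1}Y_j$ met $A$ in a set of dimension $d(A\cap B_0)$, its value of $\Psi$ would be at least $\Psi(B_0)+\kappa\eta/2$. This is impossible. So the set $B=B_0\setminus\bigcup_j\pi_j^{-1}Y_j$ has $d(A\cap B)=d(A\cap B_0)$.

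It follows that $\Psi(B)\ge\Psi(B_0)$, which gives \eqref{E:max}. It also follows that $\lambda(d(B_0)-d(B))\le\gamma$. Hence $a_j\le e_j(B)+\eta$, and the second bound on the fibers shows that $B$ is $\eta$-regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:general}]
We first recall the usual refinement of a $\delta$-separated set $A$. For each $j$, divide $A$ into \emph{$j$-classes} according to the grid cube containing $\pi_jx$. Repeatedly delete any $j$-class that has fewer than $\#A/(2M\sN(\pi_jA))$ remaining points. At most half of $A$ is deleted. The remainder $A^\circ$ has $d(A^\circ)=d(A)$, and each of its nonempty $j$-classes has at least $\delta^{-e_j(A)+o(1)}$ points.

Fix a large integer $N$ and a small $\eta>0$, and put $\lambda_k=k/N$. Let $A_0=A$ and $B_0=U$. For $0\le k\le N$, obtain $B_{k+1}$ from Lemma \ref{L:select} applied to $A_k^\circ$ and $\lambda_{k+1}$. Put $A_{k+1}=A_k^\circ\cap B_{k+1}$, and write $\Delta_k=d(B_k)-d(B_{k+1})$.

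\textbf{Step 1.} Use \eqref{E:max} for $B_k$ with competitor $B_{k+1}$, and for $B_{k+1}$ with competitor $B_k$. We get
\[
\lambda_k\Delta_k-\eta\le d(A_k)-d(A_{k+1})\le\lambda_{k+1}\Delta_k+\eta,
\]
the lower bound being trivial for $k=0$. Since $\sum\Delta_k\le n$, it follows that
\begin{equation}\label{E:total}
\sum_{k=0}^N\big|d(A_k)-d(A_{k+1})-\lambda_{k+1}\Delta_k\big|\lesssim N^{-1}+N\eta.
\end{equation}

\textbf{Step 2.} Consider the tame set
\[
B'=B_k\cap\pi_j^{-1}\big((\pi_jB_{k+1})^{2n\delta}\big).
\]
It contains every $j$-class of $A_k^\circ$ that meets $A_{k+1}$. Using this and the regularity of $B_k$, we have
\[
d(A_k^\circ\cap B')\ge d(\pi_jA_{k+1})+e_j(A_k),\qquad d(B')\le d(\pi_jB_{k+1})+e_j(B_k)+\eta.
\]
Insert these bounds in \eqref{E:max} for $B_{k+1}$. Since $\lambda_{k+1}\le2$, we obtain
\begin{equation}\label{E:fiber}
e_j(A_k)-e_j(A_{k+1})\le\lambda_{k+1}\big(e_j(B_k)-e_j(B_{k+1})\big)+3\eta.
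\end{equation}

\textbf{Step 3.} Combine \eqref{E:total} and \eqref{E:fiber}, and sum by parts:
\[
\Phi(A)\le\frac1N\sum_{k=0}^N\Phi(B_k)+\Phi(A_{N+1})-\lambda_{N+1}\Phi(B_{N+1})+O(N^{-1}+N\eta).
\]
Compare $B_{N+1}$ with a single point of $A_N^\circ$ in \eqref{E:max}. Since $\lambda_{N+1}=1+1/N$, this shows that $d(A_{N+1})\le d(B_{N+1})\le N\eta$. So the two terms with index $N+1$ are $O(N\eta)$. By \eqref{E:tamePhi},
\[
\Phi(A)\le(1+N^{-1})\Phi_*+O(N^{-1}+N\eta).
\]
Letting $\eta\to0$ and then $N\to\infty$ gives $\Phi(A)\le\Phi_*$.
\end{proof}

\end{document}
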